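\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{lemm}[theo]{Lemma}

\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bN}{{\mathbb N}}
\newcommand{\bE}{{\mathbb E}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cF}{{\cal F}}
\newcommand{\bu}{{\bf u}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diag}{{\rm diag}}

\begin{document}

\begin{center}
{\large\bf A variance criterion for Anderson localization in one dimension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
{\bf Summary} \ We prove localization for one-dimensional discrete Schr\"odinger operators with independent potentials of arbitrary distributions. Apart from a weak tail condition, the only assumption is that a sum of truncated variances exceeds a constant multiple of $\log n$. This order of growth is optimal. The result covers Bernoulli potentials of size $n^{-\alpha}$, $\alpha<1/2$, over any bounded background. For $\alpha=1/2$ and zero background, we locate the transition from point to singular continuous spectrum, again with no regularity assumption.
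\end{quote}

\section{Introduction and main results} \label{sec1}

Let $V_n$ be independent real random variables, indexed by $\bZ$ or by $\bN=\{1,2,\ldots\}$. Let $H$ be the self-adjoint operator on $\ell^2(\bZ)$ or $\ell^2(\bN)$ given by
\[(Hu)_n=u_{n+1}+u_{n-1}+V_nu_n,\]
with $u_0=0$ in the case of $\bN$. If the $V_n$ are identically distributed and not constant, then $H$ almost surely has pure point spectrum. Kunz and Souillard \cite{KS} proved this for distributions with a density. Carmona, Klein and Martinelli \cite{CKM} proved it for all distributions with a finite moment of some positive order, including Bernoulli distributions.

When the distributions vary with $n$, two kinds of results are known. In the first, the randomness may decay, but some absolute continuity is required. For $V_n=\lambda n^{-\alpha}X_n$ with $X_n$ identically distributed, Simon \cite{simon} proved localization for $\alpha<1/2$, and Delyon, Simon and Souillard \cite{DSS} found a spectral transition at $\alpha=1/2$. Both papers assume a density. Kiselev, Last and Simon \cite{KLS} computed the growth of solutions at a fixed energy for any bounded centered $X_n$. For $\alpha\leq 1/2$, they obtained the spectral type by averaging, over the boundary condition or over an absolutely continuous $V_1$. Such an argument says nothing about a prescribed boundary condition, because point spectrum is unstable under changes of it \cite{DMS}.

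In the second kind of result, the distributions may be singular, but the randomness may not decay. Gorodetski and Kleptsyn \cite{GK} proved localization for uniformly bounded $V_n$ whose variances are bounded away from zero. We also recall preprints of Zieber on unbounded potentials, and of Hurtado and Raman on identically distributed potentials with logarithmic moments, in which the randomness does not decay either. To our knowledge, localization has remained open when the distributions are singular and the randomness decays, even for $V_n=\pm n^{-\alpha}$ with independent fair signs. This paper solves that problem.

Let $V_n'$ be an independent copy of $V_n$. For integers $a\leq b$, put
\begin{equation}
s_n=\bE\min\{(V_n-V_n')^2,\,1\},\qquad S(a,b)=\sum_{a<k<b}\min(s_k,s_{k+1}). \label{clock}
\end{equation}
Write $S_n=S(0,n)$ for $n\geq 0$ and $S_n=S(n,0)$ for $n<0$. Adding a deterministic sequence to $V$ does not change these numbers. A {\em solution at energy} $E\in\bR$ is a nonzero real sequence with $u_{n+1}+u_{n-1}+V_nu_n=Eu_n$ for all $n$ in the index set, and with $u_0=0$ in the case of $\bN$. Throughout the paper, $\eps=10^{-6}$.

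\begin{theo} \label{th1}
Assume the following two conditions.
\vspace{1ex}

\noindent (L1) \ $\sum_n\bP(|V_n|>e^{\eps S_n})<\infty$; and

\noindent (L2) \ $\eps S_n\geq\log|n|$ for all sufficiently large $|n|$.
\vspace{1ex}

\noindent Then the following statements hold almost surely.
\vspace{1ex}

\noindent (a) \ At every real energy, every solution with $u_n=O(e^{\eps S_n})$ satisfies $u_n=O(e^{-2\eps S_n})$.

\noindent (b) \ $H$ has pure point spectrum.

\noindent (c) \ For every $K>0$, there is a random constant $C<\infty$ such that for all $n$,
\[\sup_{t\in\bR}\,|\langle\delta_n,\,e^{-itH}1_{[-K,K]}(H)\delta_1\rangle|\ \leq\ Ce^{-\eps S_n}.\]
\end{theo}

In particular, a uniformly bounded potential is localized whenever $S_n/\log|n|\to\infty$. The minimum in (\ref{clock}) cannot be replaced by $s_k$. Indeed, if $V_n=0$ for odd $n$, then $0,1,0,-1,0,1,\ldots$ is a solution at energy $0$ whatever the other values are, and (a) fails.

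The value of $\eps$ is far from optimal, but the logarithm in (L2) is the correct order of growth. This follows from our second result.

\begin{theo} \label{th2}
Let the index set be $\bN$ and let $\lambda>0$. Assume $\bE V_n=0$, $\bE V_n^2=\lambda^2/n$, and $|V_n|\leq Cn^{-1/2}$ for a constant $C$. Then almost surely, $H$ has essential spectrum $[-2,2]$, and its spectrum is purely singular continuous on $\{E:\,E^2<4-\lambda^2\}$ and pure point outside this set. Moreover, for almost every $E\in(-2,2)$ with respect to the spectral measure, the solution at energy $E$ satisfies
\begin{equation}
\lim_{n\to\infty}\frac{\log(u_n^2+u_{n+1}^2)}{\log n}\ =\ -\frac{\lambda^2}{4-E^2}. \label{rate}
\end{equation}
\end{theo}

This is the phase diagram found in \cite{KLS}, now without averaging. Here $S_n\sim 2\lambda^2\log n$, so Theorem~\ref{th1} would be false with $S_n\geq c\log n$ in place of (L2), for any $c<8$.
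\vspace{2ex}

\noindent {\bf Example 1:} \ Let $V_n=b_n+\lambda(1+|n|)^{-\alpha}X_n$, where $b_n$ is any bounded real sequence, $\lambda\neq0$, and the $X_n$ are independent, identically distributed, bounded and not constant. If $0\leq\alpha<1/2$, then $S_n$ is of order $|n|^{1-2\alpha}$, and Theorem~\ref{th1} applies. It also applies for $\alpha=1/2$ when $|\lambda|$ is large. For $V_n=\pm\lambda n^{-\alpha}$ on $\bN$, the spectrum in $(-2,2)$ is purely absolutely continuous when $\alpha>1/2$ by \cite{KLS}. Hence Theorems~\ref{th1} and \ref{th2} complete the phase diagram of this model.
\vspace{2ex}

\noindent {\bf Example 2:} \ Let $V_n=b_n+X_n$, where $b_n$ is bounded, and $X_n$ equals $1$ with probability $p_n\leq1/2$ and $0$ otherwise. Then $s_n\geq p_n$, so localization holds whenever $|n|p_n\to\infty$.
\vspace{2ex}

\noindent {\bf Example 3:} \ If the $V_n$ are identically distributed and not constant, then $S_n$ is of order $|n|$, and (L1) is equivalent to $\bE\log^+|V_1|<\infty$. Thus one logarithmic moment suffices for exponential localization. The bounded potentials treated in \cite{GK} also satisfy (L1) and (L2).
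\vspace{2ex}

Our use of truncated variances is suggested by Liao's three-series theorem on Lie groups \cite{Liao}. There an independent product is centered by deterministic factors, which turns it into a product of conjugated factors close to the identity. A second order expansion then produces martingales, and time is measured by the accumulated truncated variance. The sum $S_n$ is a similar clock for the transfer matrices in $SL(2,\bR)$. In \S\ref{sec2} we show that no deterministic centering keeps their product bounded, with a probability estimate that is exponential in this clock. In \S\ref{sec3} and \S\ref{sec4} we center instead along a given solution. This shows that a solution with two distant peaks makes two independent products small at the same energy, which is unlikely. No Wegner estimate or Lyapunov exponent is needed. In \S\ref{sec5} we prove Theorem~\ref{th2} by centering at the means and using second order martingales.

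Several other ideas are borrowed. Estimating random products by an averaged unitary representation is done in \cite{SVW,goldsheid}. Testing one block at finitely many energies supplied by an independent block is a standard step in localization proofs; see \cite{DK,JZ,MS}. The approximation of the spectral measure in \S\ref{sec5} is of the type introduced by Carmona \cite{carmona}, and a related change of measure for eigenvectors appears in \cite{RV}.

\section{Growth of products} \label{sec2}

Norms of vectors are Euclidean, and norms of matrices are operator norms. For a solution $u$ at energy $E$, let $\bu_k=(u_{k+1},u_k)^T$ and $R_k=\Vert\bu_k\Vert>0$. Then $\bu_k=A_k(E)\bu_{k-1}$, where
\[A_k(E)=\begin{pmatrix}E-V_k&-1\\1&0\end{pmatrix}=\nu(E-V_k)\,w,\qquad \nu(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad w=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.\]
Note that $\Vert A_k^{-1}\Vert=\Vert A_k\Vert\leq|E|+|V_k|+1$. For $a\leq b$, let $T_{a,b}(E)=A_b(E)\cdots A_{a+1}(E)$, with $T_{a,a}=I$. This matrix depends only on $V_{a+1},\ldots,V_b$, and its entries are polynomials in $E$ of degree at most $b-a$.

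\begin{lemm} \label{legrowth}
For every $E\in\bR$, every non-random $g\in SL(2,\bR)$ and every $L>0$,
\[\bP\big(\Vert T_{a,b}(E)g\Vert\leq L\big)\ \leq\ L\,e^{-S(a,b)/1200}.\]
\end{lemm}

\noindent {\bf Proof:} \ Let $\pi(g)f=f\circ g^{-1}$, a unitary representation of $SL(2,\bR)$ on $L^2(\bR^2)$. Put $N_k=\bE\,\pi(\nu(E-V_k))$. It is a contraction, and it is normal because the matrices $\nu(t)$ commute. We have $\bE\,\pi(A_k)=N_k\pi(w)$. With $\theta=\min(s_k,s_{k+1})$, we claim that
\begin{equation}
\Vert N_{k+1}\pi(w)N_k\Vert^2\ \leq\ 1-\theta/300. \label{gap}
\end{equation}

Suppose not. Choose a unit vector $h$ with $\Vert N_{k+1}\pi(w)N_kh\Vert^2>1-\theta/300$, and let $f=N_kh/\Vert N_kh\Vert$. Since $\Vert N_kf\Vert=\Vert N_k^*f\Vert\geq\Vert N_kh\Vert$, both $\Vert N_kf\Vert^2$ and $\Vert N_{k+1}\pi(w)f\Vert^2$ exceed $1-\theta/300$. Therefore
\[\bE\Vert\pi(\nu(V_k-V_k'))f-f\Vert^2\ =\ 2-2\Vert N_kf\Vert^2\ <\ s_k/150.\]
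By the definition of $s_k$, there is $t\neq0$ with $\Vert\pi(\nu(t))f-f\Vert^2<\min(t^2,1)/150$. Let $q=\lceil2/|t|\rceil$ and $t_1=q|t|\geq2$. Because $q\min(|t|,1)\leq3$, the triangle inequality gives
\[\Vert\pi(\nu(\pm t_1))f-f\Vert\ <\ 3/\sqrt{150}\ <\ 1/4.\]
The same argument for $N_{k+1}$ and $\pi(w)f$ gives $t_2\geq2$ such that the two lower triangular matrices $w^{-1}\nu(\pm t_2)w$ also move $f$ by less than $1/4$.

Let $\rho$ be the probability measure $|f|^2dx$. If $g$ is one of these four matrices, then for every Borel set $B$,
\[|\rho(gB)-\rho(B)|\ \leq\ \tfrac12\,\big\Vert\,|f\circ g|^2-|f|^2\big\Vert_1\ \leq\ \Vert f\circ g-f\Vert\ <\ 1/4.\]
Now use the ping-pong sets $C_1=\{|x_1|>|x_2|\}$ and $C_2=\{|x_1|<|x_2|\}$. The two sets $\nu(\pm t_1)C_2$ are disjoint subsets of $C_1$, so $\rho(C_1)>2\rho(C_2)-1/2$. The lower triangular matrices give $\rho(C_2)>2\rho(C_1)-1/2$ in the same way. Adding these inequalities contradicts $\rho(C_1)+\rho(C_2)=1$. This proves (\ref{gap}).

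By independence, $\bE\,\pi(T_{a,b})=N_b\pi(w)\cdots N_{a+1}\pi(w)$. Group these factors in pairs $(k,k+1)$, with $k$ of the parity that contributes at least half of $S(a,b)$. Then (\ref{gap}) gives $\Vert\bE\,\pi(T_{a,b})\Vert\leq e^{-S(a,b)/1200}$.

Let $D$ be the unit disk, of area $|D|$. If $\Vert T_{a,b}g\Vert\leq L$, then $T_{a,b}gD\subset LD$. Hence
\[|D|\,\bP(\Vert T_{a,b}g\Vert\leq L)\ \leq\ \bE\langle\pi(T_{a,b})1_{gD},1_{LD}\rangle\ \leq\ e^{-S(a,b)/1200}L\,|D|.\quad\Box\]

\section{Localization, part 1} \label{sec3}

We begin with two deterministic lemmas. The first centers the transfer matrices along a solution.

\begin{lemm} \label{leframe}
Let $u$ be a solution at energy $E$. Let $a<c$, $Q\geq c-a$ and $d>0$. Assume $\Vert A_k(E)\Vert\leq Q$ for $a<k\leq c$, and $d\leq R_k\leq Q$ for $a\leq k\leq c$. Let $F_k$ be the rotation taking $e_1=(1,0)^T$ to $\bu_k/R_k$, and put
\[r_k=QR_k/d,\qquad\Phi_k=F_k\,\diag(r_k,\,1/r_k).\]
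Then $\Vert\Phi_k\Vert=\Vert\Phi_k^{-1}\Vert=r_k$, and
\[\Vert\Phi_l^{-1}T_{k,l}(E')\Phi_k\Vert\leq8\qquad\mbox{for $a\leq k\leq l\leq c$ and $|E'-E|\leq d^2Q^{-5}$.}\]
\end{lemm}

\noindent {\bf Proof:} \ We have $1\leq Q\leq r_k\leq Q^2/d$, which gives the first assertion. Since $\Phi_ke_1=(Q/d)\bu_k$, the matrix $\Phi_k^{-1}A_k(E)\Phi_{k-1}$ fixes $e_1$. It has determinant one, so it equals $\nu(\tau_k)$ for some $\tau_k$, and
\[|\tau_k|\ \leq\ \Vert A_k(E)\Vert/(r_kr_{k-1})\ \leq\ 1/Q.\]
Replacing $E$ by $E'$ changes this matrix by at most $|E'-E|\,r_kr_{k-1}\leq1/Q$ in norm. Thus $\Phi_l^{-1}T_{k,l}(E')\Phi_k$ is a product of at most $Q$ matrices of norm at most $1+2/Q$, and $e^2<8$. \ $\Box$
\vspace{2ex}

The second lemma says that a peak of the solution makes the transfer matrix vary quickly with the energy.

\begin{lemm} \label{levary}
Let $u$ be a solution at energy $E$, let $0<b-a\leq Q$, and let $g\in SL(2,\bR)$. Assume $\Vert g^{-1}\bu_a\Vert\leq m$ and $R_b\leq m$. Then for any $\delta>0$, some entry of $T_{a,b}(\cdot)g$ has oscillation at least
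\[\frac{\delta}{Qm^2}\sum_{a<k\leq b}u_k^2\]
on the interval $[E-\delta,E+\delta]$.
\end{lemm}

\noindent {\bf Proof:} \ Let ${\bf v}_k=T_{a,k}'(E)\bu_a$, where the prime denotes the derivative in $E$. Then ${\bf v}_a=0$ and ${\bf v}_k=A_k(E){\bf v}_{k-1}+u_ke_1$. Hence $\det({\bf v}_k,\bu_k)=\det({\bf v}_{k-1},\bu_{k-1})+u_k^2$, and
\[\sum_{a<k\leq b}u_k^2\ =\ \det({\bf v}_b,\bu_b)\ \leq\ m^2\,\Vert T_{a,b}'(E)g\Vert.\]
So some entry $q$ of $T_{a,b}(\cdot)g$ satisfies $|q'(E)|\geq(2m^2)^{-1}\sum_{a<k\leq b} u_k^2$. Bernstein's inequality states that $|p'(0)|\leq N\max_{[-1,1]}|p|$ for a polynomial $p$ of degree at most $N$. Apply it after rescaling and subtracting the midpoint of the range of $q$. It shows that the oscillation of $q$ is at least $2\delta|q'(E)|/Q$. \ $\Box$
\vspace{2ex}

From now until the end of \S\ref{sec4}, assume (L1) and (L2). A {\em window} is a pair of integers $a\leq0\leq c$ with $a<c$, and with $a=0$ if the index set is $\bN$. To a window we attach the non-random number
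\[Q=e^{2\eps S(a,c)}.\]
Note that $S_k\leq S(a,c)$ for $a\leq k\leq c$. By (L2), all but finitely many windows satisfy
\begin{equation}
Q\geq100\qquad{\rm and}\qquad c-a\leq Q. \label{large}
\end{equation}

Fix such a window. Let $B$ be a $2\times2$ matrix of real polynomials of degree at most $Q$. Define $\cE(B)$ to be the union of
\begin{itemize}
\item the grid $Q^{-10}\bZ\cap[-Q,Q]$, and
\item the set of real points at which some non-constant entry of $B$ takes a value in $Q^{-10}\bZ\cap[-Q^5,Q^5]$.
\end{itemize}
The number of points in $\cE(B)$ is at most $2Q^{11}+1+4Q(2Q^{15}+1)\leq Q^{17}$. For integers $a\leq b\leq c$ and $0\leq j\leq Q^2$, put
\begin{equation}
g_j=\diag(2^j,2^{-j}),\qquad B_1(E)=T_{a,b}(E)g_j,\qquad B_2(E)=T_{b,c}(E). \label{B12}
\end{equation}
Call the window {\em resonant} if, for some such $b$ and $j$, there is an interval $J$ that meets both $\cE(B_1)$ and $\cE(B_2)$, and on which $\Vert B_1\Vert\leq Q^7$ and $\Vert B_2\Vert\leq Q^7$.

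\begin{lemm} \label{lewindow}
Almost surely, only finitely many windows are resonant.
\end{lemm}

\noindent {\bf Proof:} \ Fix a window satisfying (\ref{large}), and write $S=S(a,c)$. There are at most $Q^4$ choices of $(b,j)$; fix one. Since $S\leq S(a,b)+S(b,c)+1$, one of $S(a,b)$ and $S(b,c)$ is at least $(S-1)/2$. Suppose it is $S(a,b)$; the other case is symmetric.

If an interval $J$ as above exists, then $\Vert B_1(E')\Vert\leq Q^7$ at some $E'\in\cE(B_2)$. The set $\cE(B_2)$ depends only on $V_{b+1},\ldots,V_c$, which are independent of $B_1$. Condition on these variables and apply Lemma~\ref{legrowth} at each point of $\cE(B_2)$. Summing also over $(b,j)$, we see that the window is resonant with probability at most
\[Q^4\cdot Q^{17}\cdot Q^7\,e^{-(S-1)/2400}\ \leq\ 2\,Q^{28}\,Q^{-200}\ \leq\ (c-a)^{-3}.\]
Here we used $1/(4800\eps)>200$. At most $\ell+1$ windows have $c-a=\ell$, so these bounds are summable, and the Borel-Cantelli Lemma applies. \ $\Box$

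\section{Localization, part 2} \label{sec4}

By (L1), almost surely $\sup_k|V_k|e^{-\eps S_k}<\infty$. Fix a realization of the potential for which this bound and the conclusion of Lemma~\ref{lewindow} hold. The rest of the proof of Theorem~\ref{th1} is deterministic.

\begin{lemm} \label{lepeaks}
For every $K\geq1$ there is $p_0$ with the following property. If $u$ is a solution at an energy $E\in[-K,K]$, and $R_k\leq Ke^{\eps S_k}$ for all $k$, then
\[\min(R_0,R_p)\ <\ e^{-2\eps S_p}\qquad\mbox{for all }|p|\geq p_0.\]
\end{lemm}

\noindent {\bf Proof:} \ Choose $p_0$ so large that every window with $c-a\geq p_0$ satisfies (\ref{large}), is not resonant, and has
\[K\leq Q-1,\qquad Ke^{\eps S_k}\leq Q\ \ (a\leq k\leq c),\qquad K+|V_k|+1\leq Q\ \ (a<k\leq c).\]
This is possible because $e^{\eps S_k}\leq Q^{1/2}$ in the window, and $Q\to\infty$ as $c-a\to\infty$. The choice does not depend on $u$ or $E$. On such a window, Lemma~\ref{leframe} applies with any positive lower bound $d$ for $R_a,\ldots,R_c$.

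We first show that $\liminf_{k\to\infty}R_k=0$. Otherwise, for large $c$, the window $(0,c)$ has $R_k\geq1/Q$ for $0\leq k\leq c$. Take $d=1/Q$ in Lemma~\ref{leframe}. Then $r_k\leq Q^3$, so $\Vert T_{0,c}\Vert\leq8Q^6\leq Q^7$ on $J=[E-Q^{-7},E+Q^{-7}]$. The interval $J$ meets the grid, which is contained in every set $\cE(B)$. Taking $b=c$ and $j=0$ in (\ref{B12}) shows that the window is resonant, a contradiction. On $\bZ$, the windows $(a,0)$ give $\liminf_{k\to-\infty}R_k=0$ in the same way.

Now suppose that $|p|\geq p_0$ and that both $R_0$ and $R_p$ are at least $e^{-2\eps S_p}$. Let $p_1=\min(0,p)$ and $p_2=\max(0,p)$. Choose $b\in[p_1,p_2]$ with
\[R_b\ =\ m\ :=\ \min_{p_1\leq k\leq p_2}R_k.\]
Let $c$ be the smallest integer greater than $p_2$ with $R_c\leq m$. On $\bZ$, let $a$ be the largest integer less than $p_1$ with $R_a\leq m$. On $\bN$, let $a=0$. These integers exist by the previous paragraph, and $(a,c)$ is a window with $c-a\geq p_0$. We will show that it is resonant.

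Since $S_p\leq S(a,c)$, we have
\begin{equation}
R_{p_1}\geq1/Q\qquad{\rm and}\qquad R_{p_2}\geq1/Q. \label{peaks}
\end{equation}
Also $R_k\geq m$ for $a<k<c$, and one step changes $R_k$ by a factor of at most $Q$. So Lemma~\ref{leframe} applies with $d=m/Q$, on the interval
\[J=[E-\delta,E+\delta],\qquad\delta=m^2Q^{-7}.\]
Here $r_k=Q^2R_k/m$, so $r_b\leq Q^2$ and $r_c\leq Q^2$. We next choose $j$ such that
\begin{equation}
\Vert\Phi_a^{-1}g_j\Vert\leq Q^2\qquad{\rm and}\qquad\Vert g_j^{-1}\bu_a\Vert\leq m. \label{start}
\end{equation}
On $\bZ$, take $j=0$. On $\bN$, we may assume $\bu_0=R_0e_1$, so that $F_0=I$. Take $j\geq0$ with $2^{-j}R_0\leq m<2^{1-j}R_0$. Because $m\geq R_0Q^{-Q}$, we have $j\leq Q^2$. Then $\Phi_0^{-1}g_j=\diag(\kappa,1/\kappa)$ with $\kappa=2^jm/(Q^2R_0)\in[Q^{-2},2Q^{-2})$, and (\ref{start}) follows.

Define $B_1$ and $B_2$ by (\ref{B12}) with these $b$ and $j$. By Lemma~\ref{leframe} and (\ref{start}),
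\begin{equation}
\Vert B_1\Vert,\ \Vert B_2\Vert\ \leq\ 8Q^4\ \leq\ Q^5\qquad\mbox{on }J. \label{small}
\end{equation}
It remains to check that $J$ meets $\cE(B_1)$ and $\cE(B_2)$. If $m\geq1/Q$, then $\delta\geq Q^{-9}$, and $J$ meets the grid.

If $m<1/Q$, then $p_1<b<p_2$ by (\ref{peaks}). Hence
\[\sum_{a<k\leq b}u_k^2\ \geq\ R_{p_1}^2\ \geq\ Q^{-2},\qquad\sum_{b<k\leq c}u_k^2\ \geq\ R_{p_2}^2\ \geq\ Q^{-2},\]
where on $\bN$ we used $u_0=0$. Apply Lemma~\ref{levary} to $(a,b)$ with $g=g_j$, and to $(b,c)$ with $g=I$. Each of $B_1$ and $B_2$ has an entry whose oscillation on $J$ is at least $\delta Q^{-3}m^{-2}=Q^{-10}$. Such an entry is non-constant and takes on $J$ a value in $Q^{-10}\bZ$. By (\ref{small}), this value lies in $[-Q^5,Q^5]$. So $J$ meets both sets, and the window is resonant. This contradicts the choice of $p_0$. \ $\Box$
\vspace{2ex}

\noindent {\bf Proof of Theorem~\ref{th1}:} \ A solution as in (a) satisfies the hypothesis of Lemma~\ref{lepeaks} for some $K$. Since $R_0>e^{-2\eps S_p}$ for large $|p|$, the lemma gives $R_p<e^{-2\eps S_p}$ for large $|p|$. This proves (a).

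For (b), we use the theorem on generalized eigenfunctions (see \cite{CL}): for any real potential, at almost every $E$ with respect to the spectral measures of $H$, there is a solution with $u_n=O(|n|)$. By (L2) and (a), this solution is $O(|n|^{-2})$, and so it is an eigenvector. The spectral measures are therefore carried by the countable set of eigenvalues.

For (c), we may assume $K\geq1$. Let $\psi^i$ be a real orthonormal eigenbasis of the range of $1_{[-K,K]}(H)$, and let $R_k^i\leq1$ be the corresponding norms. Let $N(t)$ be the number of $i$ with $R_0^i\geq e^{-2\eps t}$. For such an $i$ and large $t$, Lemma~\ref{lepeaks} and (L2) give
\[R_p^i\ <\ e^{-2\eps S_p}\ \leq\ |p|^{-2}\qquad\mbox{whenever }S_p\geq t.\]
So at least half of the squared norm of $\psi^i$ lies on $\{p:\,S_p<t\}$. By (L2), this set has at most $3e^{\eps t}$ points. Since $\sum_i(\psi_p^i)^2\leq1$ for each $p$, we obtain $N(t)\leq6e^{\eps t}$ for large $t$.

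Now sort the indices $i$ by the size of $R_0^i$, and use Lemma~\ref{lepeaks} for those with $R_0^i\geq e^{-2\eps S_n}$. For large $|n|$,
\[\sum_i|\psi_1^i\psi_n^i|\ \leq\ N(S_n)e^{-2\eps S_n}+\sum_{l=0}^\infty N(S_n+l+1)e^{-2\eps(S_n+l)}\ \leq\ Ce^{-\eps S_n}.\]
The left side bounds the supremum in (c), and it is at most $1$ for all $n$. \ $\Box$

\section{The critical case} \label{sec5}

We now prove Theorem~\ref{th2}. Since $V_n\to0$, the essential spectrum is $[-2,2]$, and only $(-2,2)$ has to be studied. Write $E=2\cos k$ with $0<k<\pi$, and put $\beta=\lambda^2/(4-E^2)$. Let $u$ be the solution with $u_1=1$, and let $\cF_n$ be the $\sigma$-algebra generated by $V_1,\ldots,V_n$.

Set $\zeta_n=u_{n+1}-e^{-ik}u_n$, so that $\zeta_0=1$ and $|\zeta_n|$ is comparable to $R_n$. These are the modified Pr\"ufer variables of \cite{KLS}. In them, the mean of $A_n(E)$ acts as multiplication by $e^{ik}$, so the analogue of the centering in \cite{Liao} is a rotation. Let $\phi_n=\arg(e^{ik}\zeta_{n-1})$, which is $\cF_{n-1}$-measurable, and let $v_n=V_n/\sin k$. The equation for $u$ becomes $\zeta_n=|\zeta_{n-1}|(e^{i\phi_n}-v_n\sin\phi_n)$. Hence
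\begin{equation}
\frac{|\zeta_n|^2}{|\zeta_{n-1}|^2}=1-v_n\sin2\phi_n+v_n^2\sin^2\phi_n,\qquad\phi_{n+1}=\phi_n+k+O(n^{-1/2})\pmod{2\pi}. \label{prufer}
\end{equation}
Here and below, error terms are bounded by non-random constants, uniformly for $E$ in compact subsets of $(-2,2)$. The ratio in (\ref{prufer}) lies between two positive constants of this kind.

For $0\leq s\leq2$, define
\[h_n(s)=\bE\big[(|\zeta_n|/|\zeta_{n-1}|)^{-2s}\mid\cF_{n-1}\big],\qquad M_n(s)=\frac{|\zeta_n|^{-2s}}{h_1(s)\cdots h_n(s)}.\]
For fixed $E$ and $s$, the process $M_n(s)$ is a positive martingale of mean one. For fixed $n$ and $s$, it is continuous in $E$.

\begin{lemm} \label{lemart}
For every compact $J\subset(-2,2)\setminus\{0\}$, there is a constant $C$ such that
\[C^{-1}\ \leq\ M_n(s)\,|\zeta_n|^{2s}\,n^{\beta s(s-1)}\ \leq\ C\qquad\mbox{for $E\in J$, $0\leq s\leq2$ and $n\geq1$.}\]
\end{lemm}

\noindent {\bf Proof:} \ Expand the power $-s$ of the ratio in (\ref{prufer}) to second order in $v_n$. Since $\bE v_n=0$ and $\bE v_n^2=4\beta/n$, we get
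\[\log h_n(s)=\frac\beta n\big[s(s-1)+2s\cos2\phi_n-s(s+1)\cos4\phi_n\big]+O(n^{-3/2}).\]
For $q=2$ and $q=4$, (\ref{prufer}) gives
\[(e^{iqk}-1)e^{iq\phi_n}=e^{iq\phi_{n+1}}-e^{iq\phi_n}+O(n^{-1/2}).\]
Summation by parts then shows that the partial sums of $\sum_nn^{-1}e^{iq\phi_n}$ are bounded by a constant times $|e^{iqk}-1|^{-1}$. This quantity is bounded on $J$. So $\sum_{l\leq n}\log h_l(s)=\beta s(s-1)\log n+O(1)$. \ $\Box$
\vspace{2ex}

Let $\mu$ be the spectral measure of $H$ for the cyclic vector $\delta_1$. Let $\mu_N$ be the corresponding measure when $V_n$ is replaced by $0$ for $n>N$. The truncated operators converge to $H$ in norm, so $\mu_N\to\mu$ weakly. On $(-2,2)$,
\begin{equation}
d\mu_N(E)=\frac{\sin k}{\pi|\zeta_N|^2}\,dE. \label{density}
\end{equation}
To see this, let $\psi$ solve the truncated difference equation with $\psi_n=e^{-ikn}$ for $n\geq N$. The boundary value of the Borel transform of $\mu_N$ is $-\psi_1/\psi_0$. Constancy of Wronskians gives ${\rm Im}(-\psi_1/\psi_0)=\sin k/|\psi_0|^2$ and $|\psi_0|=|\zeta_N|$.

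Let $J$ be as in Lemma~\ref{lemart}. Let $Y(E)\geq0$ be $\cF_n$-measurable, continuous in $E$ and supported in $J$. By Fatou's lemma, (\ref{density}) and Lemma~\ref{lemart} with $s=1$,
\begin{equation}
\bE\int Y\,d\mu\ \leq\ C\liminf_{N\to\infty}\int_J\bE[YM_N(1)]\,dE\ =\ C\int_J\bE[YM_n(1)]\,dE. \label{tilt}
\end{equation}
This inequality takes the place of averaging over the boundary condition.

Fix $s\in(0,2)$ and a continuous function $0\leq\chi\leq1$ supported in $J$. Apply (\ref{tilt}) to
\[Y=\chi\,\max_{l\leq n}\big(M_l(s)/M_l(1)\big)^{1/2}.\]
Under the probability measure $M_n(1)\,d\bP$, the process $M_l(s)/M_l(1)$, $l\leq n$, is a positive martingale of mean one. By Doob's inequality, its maximum exceeds $x$ with probability at most $1/x$. Hence $\bE[YM_n(1)]\leq2$, and the right side of (\ref{tilt}) is bounded independently of $n$.

Let $n\to\infty$, and then let the sets $\{\chi>0\}$ exhaust $(-2,2)\setminus\{0\}$. Almost surely, for $\mu$-almost every $E$ in this set, $\sup_lM_l(s)/M_l(1)<\infty$. By Lemma~\ref{lemart}, this means
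\[\sup_{l\geq1}\big(|\zeta_l|^2\,l^{\beta s}\big)^{1-s}\ <\ \infty.\]
Letting $s\to1$ along a sequence from each side proves (\ref{rate}) for $\mu$-almost every $E\neq0$ in $(-2,2)$.

Next we check that $\mu(\{0\})=0$ almost surely. At $E=0$, the same expansion gives
\[\bE\big[\log|\zeta_n|^2-\log|\zeta_{n-1}|^2\mid\cF_{n-1}\big]=\frac\beta n\big[1+\cos4\phi_n-2\cos2\phi_n\big]+O(n^{-3/2}).\]
The partial sums of the right side are bounded below, because $1+\cos4\phi_n\geq0$ and $e^{2ik}=-1$. A martingale with bounded increments almost surely does not tend to $-\infty$. So almost surely $\zeta_n$ does not tend to $0$, and $0$ is not an eigenvalue.

It remains to read off the spectral type. By (\ref{rate}), for $\mu$-almost every $E\in(-2,2)$, the solution $u$ is square summable if $\beta>1$, and it is not square summable if $\beta<1$. Thus $\mu$ is pure point where $E^2>4-\lambda^2$, and it has no atoms where $E^2<4-\lambda^2$. The boundary between these regions has at most two points.

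Finally, for each fixed $E\in(-2,2)\setminus\{0\}$, the positive martingale $M_n(1/2)$ is almost surely bounded. So $|\zeta_n|\to\infty$ almost surely, by Lemma~\ref{lemart}. By Fubini's theorem, almost surely $|\zeta_n|\to\infty$ for Lebesgue almost every $E\in(-2,2)$. On the other hand, $\zeta_n\to0$ for $\mu$-almost every such $E$, by (\ref{rate}). Hence $\mu$ is singular, and Theorem~\ref{th2} is proved. \ $\Box$

\end{document}
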